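\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator*{\Ave}{Ave}

\begin{document}

\title{Sharp bounds for the universal sampling discretization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many points are needed to discretize the $L_p$ norm, with accuracy $\e$, on all $v$-term linear combinations of a uniformly bounded system of $N$ functions with lower Riesz constant $K$. We first prove that, for every $0<p<\infty$,
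$$
C(p)\e^{-2}(Kv)^{\max\{1,p/2\}}\log(2Kv)\log(2N/v)
$$
independent random points suffice. We then construct orthogonal systems for which no choice of points gives a better order, provided that $K$ is at most a power of $v$ and $N/v$ is at least a fixed power of $\e^{-1}\log v$. For orthonormal systems bounded by $\sqrt K$ and $p\le2$, we find the worst-case order for all $K$. In particular, there are Hadamard matrices in which every set of rows with the restricted isometry property has at least $c\e^{-2}v\log v\log(N/v)$ elements.
\end{abstract}

{\it Keywords and phrases}: Sampling discretization, Universality, Restricted isometry property, Hadamard matrices.

{\it MSC classification:} Primary 41A65; Secondary 46B09, 60E15, 65J05.

\section{Introduction}

Universal sampling discretization asks for one set of points that reproduces an integral norm on many subspaces at once. It underlies sparse sampling recovery, and for $p=2$ it is the restricted isometry problem of compressed sensing; see the surveys \cite{DKT}, \cite{DTs}.

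Let $\Omega$ be a compact subset of a Euclidean space with a Borel probability measure $\mu$, and let $\|\cdot\|_p$ be the (quasi-)norm of $L_p(\Omega,\mu)$. We consider systems $\D_N=\{g_1,\dots,g_N\}\subset C(\Omega)$ such that
\be\label{Cond1}
\|g_i\|_\infty\le1,\qquad i=1,\dots,N,
\ee
and, for some $K\ge1$,
\be\label{Cond2}
\sum_{i=1}^N|a_i|^2\le K\Bigl\|\sum_{i=1}^Na_ig_i\Bigr\|_2^2\qquad\forall a\in\mathbb C^N.
\ee
For $1\le v\le N$, let $\Sigma_v(\D_N)$ consist of all linear combinations of at most $v$ elements of $\D_N$.

\begin{Definition}
For $0<p<\infty$ and $0<\e\le1/2$, let $m(\D_N,v,p,\e)$ be the least $m$ for which there are points $\xi^1,\dots,\xi^m\in\Omega$, not necessarily distinct, with
\be\label{ud}
(1-\e)\|f\|_p^p\le\frac1m\sum_{j=1}^m|f(\xi^j)|^p\le(1+\e)\|f\|_p^p\qquad\forall f\in\Sigma_v(\D_N).
\ee
\end{Definition}

Continuing the work of Dai and Temlyakov \cite{DT}, \cite{DT2}, Kosov and Temlyakov obtained the following estimate.

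\begin{Theorem}[\cite{KT}]\label{T-KT}
Under \eqref{Cond1} and \eqref{Cond2}, for $0<p\le2$,
$$
m(\D_N,v,p,\e)\le C(p)\e^{-2}[\log\e^{-1}]^3Kv\log N\,[\log2Kv+\log\log2N]^3.
$$
\end{Theorem}

Better bounds are known for part of this range. For $1\le p\le2$ (and $v\ge4$, $K\ge16$), Dai, Kosov and Murasko \cite{DKM} showed that
$$
C(p)\e^{-2}\log\e^{-1}\,Kv\log N\log v\log(Kv)\log\log(Kv)
$$
random points suffice. For $p=2$ and fixed $K$ and $\e$, the papers \cite{RV}, \cite{Bo}, \cite{HR}, \cite{BDJR} led to the bound $Cv\log^2v\log N$. For $p=2$ and the columns of a complex Hadamard matrix, where $K=1$, Burstein, Iosevich and Krause \cite{BIK} recently obtained
$$
C\e^{-5}v\log(2v/\e)\log(2eN/v).
$$
Their theorem covers all coefficient vectors with $\|a\|_{\ell_1}\le\sqrt v\|a\|_{\ell_2}$. They remark that $\e^{-5}$ can be lowered to $\e^{-2}\log(2/\e)$, and leave the sharp dependence on $\e$ open. For $p>2$ and two-sided Riesz systems, Dai and Temlyakov proved the bound $C\e^{-7}v^{p/2}\log^2N$ (see \cite[Theorem 3.9]{DTs}).

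In the other direction, B{\l}asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR} showed that, in a wide range of $v$, the Walsh system requires $cv\log v\log(N/v)$ \emph{random} points. This does not bound $m(\D_N,v,p,\e)$ from below. Indeed, on a single subspace well-chosen weighted points save the logarithm that random points need; see \cite{RR}, \cite{DK} and the references there.

From now on
$$
r:=\max\{p,2\},\qquad \kappa:=K\max_{1\le i\le N}\|g_i\|_r^2 .
$$
Conditions \eqref{Cond1} and \eqref{Cond2} imply $1\le\kappa\le K$, so $\kappa$ may always be replaced by $K$ in the next theorem, which is proved in Section~\ref{S2}.

\begin{Theorem}\label{T-up}
Let $0<p<\infty$, $0<\e\le1/2$, $1\le v\le N$, and let $\D_N$ satisfy \eqref{Cond1} and \eqref{Cond2}. If
$$
m\ge C(p)\,\e^{-2}(Kv)^{r/2}\log(2\kappa v)\log(2N/v),
$$
then $m$ independent points with distribution $\mu$ satisfy \eqref{ud} with probability at least $1-\exp\bigl(-c(p)\e^2m(Kv)^{-r/2}\bigr)$.
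\end{Theorem}

In Section~\ref{S3} we prove a lower bound that holds for \emph{arbitrary} points.

\begin{Theorem}\label{T-low}
There is an absolute constant $C_0$ with the following property. Let $0<p<\infty$, $0<\e\le1/2$, $K\ge1$,
\be\label{range}
v\ge4\quad\text{and}\quad N\ge v\,(\e^{-1}\log_2v)^{C_0}.
\ee
Then there is a real orthogonal system $\D_N$ on a finite probability space that satisfies \eqref{Cond1} and \eqref{Cond2}, has $\kappa\le9$, and for which
$$
m(\D_N,v,p,\e)\ge c(p)\,\e^{-2}(Kv)^{r/2}\log v\log(N/v).
$$
For $p\le2$ the system $\{\sqrt K g_i\}$ is orthonormal. If, in addition, $K=1$ and $N$ is a power of two, it consists of the columns of an $N\times N$ Hadamard matrix, with the uniform measure on the rows.
\end{Theorem}

If $\{\varphi_i\}$ is orthonormal and $\|\varphi_i\|_\infty^2\le K$, then the functions $g_i=\varphi_i/\sqrt K$ satisfy \eqref{Cond1} and \eqref{Cond2}, with $\kappa=1$ for $p\le2$. Hence the two theorems give the exact order in the worst case.

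\begin{Corollary}\label{Cor}
Assume \eqref{range}, and let $0<\e\le1/2$.

1. For $0<p\le2$ and every $K\ge1$,
$$
\sup_{\D_N}m(\D_N,v,p,\e)\asymp_p\e^{-2}Kv\log v\log(N/v),
$$
where the supremum is over all orthonormal systems bounded by $\sqrt K$.

2. For $0<p<\infty$, $\gamma\ge0$ and $1\le K\le v^\gamma$,
$$
\sup_{\D_N}m(\D_N,v,p,\e)\asymp_{p,\gamma}\e^{-2}(Kv)^{\max\{1,p/2\}}\log v\log(N/v),
$$
where the supremum is over all systems satisfying \eqref{Cond1} and \eqref{Cond2}.
\end{Corollary}

Thus, in the worst case, the best points are no better than random ones. The cases not covered by Corollary~\ref{Cor} are described in Remark~\ref{R-open}.

The upper bound uses two earlier ideas. One is the splitting of a function according to the size of its values, as in \cite{Bo}, \cite{HR}. The other is the encoding of a function by the corrections made in a descent algorithm, with one potential paying for all scales, as in \cite{BIK}, \cite{BIK2}. We add three steps. For $p<2$ the descent is restarted at each scale from a sparse function with least truncated $L_2$ norm, a choice in the spirit of the interpolation method of \cite{vH}. Each scale is treated by Gaussian comparison instead of rounding, which gives exactly $\e^{-2}$. Finally, the corrections are confined to a small set of points, which replaces $K$ by $\kappa$ under the logarithm.

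The lower bound starts, as in \cite{BLLMR}, from a second moment computation for subspaces of $\mathbb F_2^n$. We amplify it by a martingale argument in the manner of Bollob\'as \cite{Bol}. We then merge many permuted Walsh systems into one orthogonal system by a product construction of Di\c t\u a's type \cite{Di}, so that every small set of points fails on one of them.

\section{Upper bounds for the error of sampling discretization}\label{S2}

In this section $p$, $v$ and a system $\D_N$ satisfying \eqref{Cond1} and \eqref{Cond2} are fixed. The letter $C$ denotes positive constants that depend only on $p$ and may change at each occurrence.

\subsection{Preliminaries}

Put
$$
W:=\{f\in\Sigma_v(\D_N)\colon\|f\|_p\le1\},
$$
$$
\tau:=2\log(eN/v),\qquad H:=(6Kv)^{r/2},\qquad\Lambda:=H^{1/p}.
$$
We identify $f=\sum a_ig_i$ with $a\in\mathbb C^N$ and regard $\mathbb C^N$ as a real space with inner product $\langle\theta,f\rangle=\operatorname{Re}\sum\overline{\theta_i}a_i$. With $1/\tau+1/\tau'=1$, consider the dual pair of norms
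$$
\|f\|:=N^{1/\tau}\Bigl(\sum_{i=1}^N|a_i|^{\tau'}\Bigr)^{1/\tau'},\qquad
\|\theta\|_*:=\Bigl(\frac1N\sum_{i=1}^N|\theta_i|^\tau\Bigr)^{1/\tau},
$$
and let $\Psi(\theta):=\frac12\|\theta\|_*^2$. By H\"older's inequality, $\|f\|_\infty\le\sum|a_i|\le\|f\|$. The four vectors $\phi$ that represent the functionals $\pm\operatorname{Re}f(x)$, $\pm\operatorname{Im}f(x)$ will be called the \emph{evaluations at} $x$. They satisfy $\|\phi\|_*\le1$.

\begin{Lemma}\label{L-norm}
If $f$ has at most $2v$ nonzero coefficients, then
\be\label{sparse}
\|f\|^2\le6Kv\|f\|_2^2.
\ee
If $f\in W$, then $\|f\|_\infty\le\|f\|\le\Lambda$. For all $\theta,\phi\in\mathbb C^N$,
\be\label{smooth}
\Psi(\theta+\phi)\le\Psi(\theta)+\langle\phi,\nabla\Psi(\theta)\rangle+\frac\tau2\|\phi\|_*^2.
\ee
\end{Lemma}

\begin{proof}
Since $\tau\ge2$, we have $\|f\|\le N^{1/\tau}(2v)^{1/2-1/\tau}\|a\|_{\ell_2}\le\sqrt{2ev}\,\|a\|_{\ell_2}$, and \eqref{sparse} follows from \eqref{Cond2}. Let $f\in W$. If $p\ge2$, then $\|f\|_2\le1$, and if $p<2$, then $\|f\|_2^2\le\|f\|^{2-p}$. In both cases \eqref{sparse} gives $\|f\|^p\le H$.

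The function $F(t):=\|\theta+t\phi\|_*^\tau$ satisfies $F''\le\tau(\tau-1)F^{1-2/\tau}\|\phi\|_*^2$ by H\"older's inequality. Hence $(\frac12F^{2/\tau})''\le\tau^{-1}F^{2/\tau-1}F''\le\tau\|\phi\|_*^2$ wherever $F\ne0$. As $\Psi$ is continuously differentiable, this proves \eqref{smooth}.
\end{proof}

The next lemma is the standard potential estimate for mirror descent.

\begin{Lemma}\label{L-desc}
Let $u\in\mathbb C^N$. Start from $\theta=0$ and make a sequence of corrections $\theta\mapsto\theta+\delta\phi/\tau$, where at each correction $\|\phi\|_*\le1$ and
$\langle\phi,u-\nabla\Psi(\theta)\rangle\ge\delta>0$. Then the sum of the numbers $\delta^2$ over all corrections is at most $\tau\|u\|^2$.
\end{Lemma}

\begin{proof}
The quantity $\frac12\|u\|^2+\Psi(\theta)-\langle\theta,u\rangle$ is nonnegative and initially equals $\frac12\|u\|^2$. By \eqref{smooth}, each correction decreases it by at least $\delta^2/(2\tau)$.
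\end{proof}

We need the following classical facts (see \cite{BLM}, \cite{LT}).

\begin{Lemma}\label{L-gauss}
Let $(G_t)_{t\in T}$ be a centered Gaussian process with continuous paths on a compact metric space. Let $\varsigma^2=\sup_t\E G_t^2$ and $d(s,t)^2=\E(G_s-G_t)^2$, and let $\mathcal N(\delta)$ be the least size of a $\delta$-net of $(T,d)$.

(a) If $T$ is finite, then $\E\max_tG_t\le\varsigma\sqrt{2\log|T|}$.

(b) (Dudley) $\E\sup_{d(s,t)\le\delta}(G_s-G_t)\le C\int_0^\delta\sqrt{\log\mathcal N(u)}\,du$.

(c) (Sudakov--Fernique) If $(G'_t)$ is another such process and $d(s,t)^2\le\E(G'_s-G'_t)^2$ for all $s,t$, then $\E\sup_tG_t\le\E\sup_tG'_t$.

(d) $\PP\bigl(\sup_tG_t>\E\sup_tG_t+\varsigma\sqrt{2u}\bigr)\le e^{-u}$ for all $u>0$.
\end{Lemma}

If $S$ is a sum of independent random variables with values in $[0,1]$, then
\be\label{chern}
\E e^S\le e^{2\E S},\qquad\PP(S\le\E S/2)\le e^{-\E S/8}.
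\ee
Finally, for independent points $X_1,\dots,X_m$ with distribution $\mu$, let
$$
\Delta:=\sup_{f\in W}\Bigl|\frac1m\sum_{k=1}^m|f(X_k)|^p-\|f\|_p^p\Bigr|.
$$
On $W$ we have $0\le|f|^p\le H$ and $\int|f|^{2p}d\mu\le H$. So Bousquet's form of Talagrand's inequality \cite{Bous} gives
\be\label{bous}
\PP\Bigl(\Delta\ge\E\Delta+\sqrt{\frac{2uH(1+2\E\Delta)}m}+\frac{uH}{3m}\Bigr)\le e^{-u},\qquad u>0.
\ee

\subsection{Partitions of a set of sparse functions}

In this subsection, $\sigma$ is a Borel probability measure on $\Omega$ and $Q$ is a number such that
\be\label{Q}
\mu\le2\sigma,\qquad Q\ge2v,\qquad H\int|g_i|^r\,d\sigma\le Q,\quad i=1,\dots,N.
\ee
Let $J$ be the least integer with $2^{Jp}\ge2v$, and put
$$
\lambda_j:=2^{-j}\Lambda\quad(0\le j\le J),\qquad\beta:=\frac1{4^JvH}.
$$
Then $2^J\le Q^C$, $\lambda_J^p\le H/v$ and $\sum_j\lambda_j^p\le CH$. Moreover,
\be\label{beta}
\beta\Lambda^2\le\lambda_J^{2-p}\qquad\text{if }p<2.
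\ee

\begin{Lemma}\label{L-diam}
Let $f,g\in W$ and $0\le j\le J$. If $p<2$, assume also that $\sigma(|f-g|>\lambda_j)\le\beta$. Then
$$
\lambda_j^{p-1}\|f-g\|\le C(H\lambda_j^p)^{1/2}.
$$
\end{Lemma}

\begin{proof}
For $p\ge2$, use $\|f-g\|\le2\Lambda$ and $\lambda_j^{p/2-1}\le\Lambda^{p/2-1}$. For $p<2$, by \eqref{beta},
$$
\|f-g\|_2^2\le\lambda_j^{2-p}\|f-g\|_p^p+8\beta\Lambda^2\le12\lambda_j^{2-p}.
$$
Now apply \eqref{sparse}, noting that $6Kv=H$ in this case.
\end{proof}

The following lemma is the main step. We write $A_j(f)$ for the cell of a partition $\cP_j$ that contains $f$.

\begin{Lemma}\label{L-part}
Let $T\subset W$ be a nonempty finite set with $\log|T|\le Cv\tau\log Q$. Then there are partitions $\cP_1,\dots,\cP_J$ of $T$ and numbers $\ell_j(A)>0$, $A\in\cP_j$, such that
\begin{gather}
\sigma(|f-g|>\lambda_j/4)\le\beta\qquad\text{whenever }f,g\in A\in\cP_j,\label{P1}\\
\sum_{j=1}^J\sum_{A\in\cP_j}e^{-\ell_j(A)}\le1,\label{P2}\\
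\sum_{j=1}^J\lambda_j^p\,\ell_j(A_j(f))\le CH\tau\log Q\qquad\forall f\in T.\label{P3}
\end{gather}
\end{Lemma}

\begin{proof}
{\it Step 1. Reference points.}
Let $M:=\lceil8\beta^{-1}\log(3J|T|^2N)\rceil$ and $b:=\beta M$. Since $\log N\le\tau+\log v$, we have $b\le Q^C\tau$. There are points $y_1,\dots,y_M\in\Omega$ such that, for all $f,g\in T$ and $1\le j\le J$,
\be\label{Y1}
\#\{k\colon|f(y_k)-g(y_k)|>\lambda_j/4\}\le b/2\ \Longrightarrow\ \sigma(|f-g|>\lambda_j/4)\le\beta,
\ee
and, for all $i$,
\be\label{Y2}
\sum_{k=1}^M|g_i(y_k)|^r\le\frac{2MQ}H+b=(2\cdot4^JvQ+1)b.
\ee
Indeed, for independent points with distribution $\sigma$, each of these $J|T|^2+N$ requirements fails with probability at most $e^{-b/8}$, by \eqref{chern}.

{\it Step 2. Locating large values.}
Put $\delta_j:=\lambda_j/12$ and
$$
\Gamma_i:=\{k\le M\colon|g_i(y_k)|>2^{-J}/48\}.
$$
By \eqref{Y2}, $|\Gamma_i|\le Q^Cb$. If $N>v^2$, call $I\subset\{1,\dots,N\}$ admissible when $|I|\le2v$, and put $\Gamma(I):=\bigcup_{i\in I}\Gamma_i$. If $N\le v^2$, call only $I=\varnothing$ admissible, and put $\Gamma(\varnothing):=\bigcup_{i\le N}\Gamma_i$. In the first case $\tau\ge\log N$. So in both cases
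\be\label{adm}
\sum_{I\text{ admissible}}e^{-\tau|I|}\le e,\qquad|\Gamma(I)|\le M_0,
\ee
for some number $M_0$ with $\tau\le M_0\le Q^C\tau$.

We claim that for every $u\in W-W$ and $1\le j\le J$ there is an admissible $I$ with
\be\label{cover}
|I|\le1+C\frac{\|u\|}{\lambda_j}\log Q,\qquad\#\{k\notin\Gamma(I)\colon|u(y_k)|>\delta_j\}\le b/4.
\ee
We may assume that $u=\sum a_ig_i\ne0$. Since $\sum|a_i|\le\|u\|\le2\Lambda$, the inequality $|u(y_k)|>\delta_j$ implies
$$
\sum_{i\colon k\in\Gamma_i}|a_i|\ge\delta_j-2\Lambda\cdot2^{-J}/48\ge\delta_j/2.
$$
In particular, each such $k$ lies in some $\Gamma_i$ with $a_i\ne0$. This proves the claim for $N\le v^2$, and shows that there are at most $2vQ^Cb$ such $k$. For $N>v^2$, form $I$ by drawing $n$ indices independently with probabilities proportional to $|a_i|$, as in Maurey's empirical method. Each such $k$ stays outside $\Gamma(I)$ with probability at most $\exp(-n\delta_j/(2\|u\|))$. For $n=\lceil C\|u\|\lambda_j^{-1}\log Q\rceil$, the expected number of them outside $\Gamma(I)$ is at most $b/4$. The claim follows.

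{\it Step 3. The partitions.}
We work in stages $j=1,\dots,J$. Before stage $j$, each $f\in T$ has a pair $(h_{j-1},\theta_{j-1})\in W\times\mathbb C^N$ that depends only on $A_{j-1}(f)$. Initially $\cP_0=\{T\}$ and $h_0=\theta_0=0$.

For $f\in T$, put $u_j:=f-h_{j-1}$ and choose an admissible $I_j$ satisfying \eqref{cover} for $u_j$. Start from $\theta=\theta_{j-1}$. As long as there are $k\in\Gamma(I_j)$ and an evaluation $\phi$ at $y_k$ with
$$
\langle\phi,u_j-\nabla\Psi(\theta)\rangle>\delta_j,
$$
replace $\theta$ by $\theta+\delta_j\phi/\tau$. Let $w_j$ be the vector that counts how often each pair $(k,\phi)$ was used, and let $n_j$ be the total number of corrections at this stage. We call $(I_j,w_j)$ the $j$-th \emph{record} of $f$. Two functions lie in the same cell of $\cP_j$ if their first $j$ records agree. The final value of $\theta$ does not depend on the order of the corrections, so it depends only on $A_j(f)$. The next pair is defined as follows.
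\begin{itemize}
\item If $p\ge2$, then $h_j:=0$ and $\theta_j$ is the final value of $\theta$.
\item If $p<2$, then $\theta_j:=0$ and $h_j$ is a fixed element of the cell $A_j(f)$ that minimizes $\int\min\{|h|,\lambda_j\}^2d\mu$ over $h\in A_j(f)$.
\end{itemize}
By Lemma~\ref{L-desc}, every stage terminates, and
\be\label{budget}
\sum_{j=1}^Jn_j\delta_j^2\le\tau\Lambda^2\quad\text{if }p\ge2,\qquad n_j\delta_j^2\le\tau\|u_j\|^2\quad\text{if }p<2.
\ee

Let $f,g\in A\in\cP_j$. For $k\in\Gamma(I_j)$, both $f(y_k)$ and $g(y_k)$ are within $\sqrt2\delta_j$ of the value of $h_{j-1}+\nabla\Psi(\theta)$ at $y_k$, where $\theta$ is the common final value. For all but at most $b/2$ of the other $k$, both are within $\delta_j$ of $h_{j-1}(y_k)$, by \eqref{cover}. Since $2\sqrt2\delta_j\le\lambda_j/4$, property \eqref{P1} follows from \eqref{Y1}.

{\it Step 4. The numbers $\ell_j$.}
Put $z:=\tau/(8M_0)\le1/8$, so that $\log(1/z)\le C\log Q$, and define
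$$
\ell_j(A_j(f)):=\sum_{l=1}^j\bigl(\tau|I_l|+n_l\log(1/z)+\tau+2\bigr).
$$
For a fixed $I_l$, the vector $w_l$ has at most $4M_0$ entries. Hence the sum of $z^{n_l}$ over all possible $w_l$ is at most $(1-z)^{-4M_0}\le e^{8M_0z}=e^\tau$. Together with \eqref{adm}, this gives $\sum_{A\in\cP_j}e^{-\ell_j(A)}\le e^{-j}$, and \eqref{P2} follows.

To prove \eqref{P3}, fix $f\in T$. As $\sum_{j\ge l}\lambda_j^p\le C\lambda_l^p$,
$$
\sum_j\lambda_j^p\ell_j(A_j(f))\le C\sum_j\lambda_j^p\bigl(\tau|I_j|+n_j\log Q+\tau\bigr).
$$
By \eqref{cover} and Lemma~\ref{L-diam}, applied to $f$ and $h_{j-1}$ at level $j-1$,
$$
\sum_j\lambda_j^p|I_j|\le CH+C\log Q\sum_j(H\lambda_j^p)^{1/2}\le CH\log Q.
$$
It remains to show that $\sum_j\lambda_j^pn_j\le CH\tau$. For $p\ge2$ this follows from \eqref{budget} and $\lambda_j^p\le144\Lambda^{p-2}\delta_j^2$.

Let $p<2$. Outside a set of $\mu$-measure at most $2\beta$ we have $|u_j|\le\lambda_{j-1}$, and therefore
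$$
|u_j|\le\min\{|f|,\lambda_{j-1}\}+\min\{|h_{j-1}|,\lambda_{j-1}\}.
$$
By the choice of $h_{j-1}$, the second term has $L_2(\mu)$ norm no larger than the first. Thus
$$
\|u_j\|_2^2\le4\int\min\{|f|,\lambda_{j-1}\}^2d\mu+8\beta\Lambda^2.
$$
Summing two geometric series, we get $\sum_j\lambda_j^{p-2}\min\{t,\lambda_{j-1}\}^2\le Ct^p$ for all $t\ge0$. Hence, by \eqref{budget}, \eqref{sparse} and \eqref{beta},
$$
\sum_j\lambda_j^pn_j\le CH\tau\sum_j\lambda_j^{p-2}\|u_j\|_2^2\le CH\tau\bigl(\|f\|_p^p+\lambda_J^{p-2}\beta\Lambda^2\bigr)\le CH\tau.
$$
This proves \eqref{P3}.
\end{proof}

\subsection{A bound for the Gaussian process}

Fix $x_1,\dots,x_m\in\Omega$, and let $\nu$ be their empirical measure. With independent standard Gaussian variables $\gamma_k$, put
$$
G(\varphi):=m^{-1/2}\sum_{k=1}^m\gamma_k\varphi(x_k),
$$
so that $\E G(\varphi)^2=\int\varphi^2d\nu$ for real $\varphi$.

\begin{Proposition}\label{P-gauss}
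Let $\sigma:=(\mu+\nu)/2$, let $Q$ satisfy \eqref{Q}, and let $R:=1+\sup_{f\in W}\int|f|^pd\nu$. Then
$$
\E\sup_{f\in W}G(|f|^p)\le C(RH\tau\log Q)^{1/2}.
$$
\end{Proposition}

\begin{proof}
{\it Step 1. Reduction to a finite set.}
If $f,g\in W$ and $\|f-g\|\le t\Lambda$, then $\bigl||f|^p-|g|^p\bigr|\le CHt^{\min\{p,1\}}$ pointwise, and so
$$
d(f,g)^2:=\int\bigl(|f|^p-|g|^p\bigr)^2d\nu\le CRHt^{\min\{p,1\}}.
$$
The set $W$ lies in $\binom Nv\le e^{v\tau}$ balls of radius $\Lambda$, each of real dimension $2v$. By the volume estimate, for $0<u\le1$ the space $(W,d)$ has a $u(RH/v)^{1/2}$-net of size at most $\exp(v\tau+Cv\log(2v/u))$. Let $T\subset W$ be such a net for $u=1$. Then $\log|T|\le Cv\tau\log Q$, and Lemma~\ref{L-gauss}(b) gives
\be\label{G1}
\E\sup_{f\in W}G(|f|^p)\le\E\max_{f\in T}G(|f|^p)+C(RH\tau\log Q)^{1/2}.
\ee

{\it Step 2. Splitting into levels.}
Apply Lemma~\ref{L-part} to $T$. For $1\le j\le J$ and $z\in\mathbb C$, let
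$$
\psi_j(z):=\min\{|z|,\lambda_{j-1}\}^p-\min\{|z|,\lambda_j\}^p.
$$
This function vanishes for $|z|\le\lambda_j$, takes values in $[0,2^p\lambda_j^p]$, and has Lipschitz constant at most $C\lambda_j^{p-1}$. For $f\in W$ we have $|f|^p=\min\{|f|,\lambda_J\}^p+\sum_j\psi_j(f)$.

In each $A\in\cP_j$ fix an element $f_A$, and put $U_j(A):=\{|f_A|>\lambda_j/2\}$. Let $f\in A$. By \eqref{P1}, outside a set of $\nu$-measure at most $2\beta$,
\be\label{incl}
\{|f|>\lambda_j\}\subset U_j(A)\subset\{|f|>\lambda_j/4\}.
\ee
By the second inclusion, the numbers $\alpha_j(A):=\lambda_j^p\nu(U_j(A))$ satisfy
\be\label{mass}
\sum_j\alpha_j(A_j(f))\le\sum_j\lambda_j^p\bigl(\nu(|f|>\lambda_j/4)+2\beta\bigr)\le CR\qquad\forall f\in T.
\ee
Consider the remainder
$$
\rho_f:=|f|^p-\sum_j\psi_j(f)\one_{U_j(A_j(f))}.
$$
It takes values in $[0,H]$. By the first inclusion in \eqref{incl}, it equals $\min\{|f|,\lambda_J\}^p$ outside a set of $\nu$-measure at most $2J\beta$. Hence $\int\rho_f^2d\nu\le\lambda_J^pR+2J\beta H^2\le3RH/v$, and by Lemma~\ref{L-gauss}(a),
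\be\label{G2}
\E\max_{f\in T}G(\rho_f)\le C(RH\tau\log Q)^{1/2}.
\ee

{\it Step 3. One cell.}
For $A\in\cP_j$, let $Z_j(A):=\max_{f\in A}G(\psi_j(f)\one_{U_j(A)})$. Let $\phi_k$ and $\phi_k'$ represent $\operatorname{Re}f(x_k)$ and $\operatorname{Im}f(x_k)$, and let $\gamma_k'$ be further independent standard Gaussian variables. Put
$$
\zeta:=m^{-1/2}\sum_{k\colon x_k\in U_j(A)}(\gamma_k\phi_k+\gamma_k'\phi_k').
$$
Adding the terms one at a time and using \eqref{smooth}, we get $\E\|\zeta\|_*^2\le2\tau\nu(U_j(A))$. The increments of the process defining $Z_j(A)$ have no larger variance than those of $C\lambda_j^{p-1}\langle\zeta,f-f_A\rangle$. By Lemma~\ref{L-gauss}(c), \eqref{P1} and Lemma~\ref{L-diam},
\be\label{cell}
\E Z_j(A)\le C\lambda_j^{p-1}\max_{f\in A}\|f-f_A\|\cdot\E\|\zeta\|_*\le C\bigl(H\tau\alpha_j(A)\bigr)^{1/2}.
\ee

{\it Step 4. All cells at once.}
The variables in the definition of $Z_j(A)$ have variance at most $4^p\lambda_j^p\alpha_j(A)$. Let $u>0$. By Lemma~\ref{L-gauss}(d), \eqref{cell} and \eqref{P2}, with probability at least $1-e^{-u}$,
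$$
Z_j(A)\le C\alpha_j(A)^{1/2}\bigl(H\tau+\lambda_j^p\ell_j(A)+\lambda_j^pu\bigr)^{1/2}\qquad\text{for all }j\text{ and }A\in\cP_j.
$$
On this event, the Cauchy--Schwarz inequality, \eqref{mass} and \eqref{P3} give
$$
\max_{f\in T}G(|f|^p-\rho_f)\le\max_{f\in T}\sum_jZ_j(A_j(f))\le CR^{1/2}\bigl(JH\tau+H\tau\log Q+Hu\bigr)^{1/2}.
$$
Since $J\le C\log Q$, integrating this tail bound shows that the left side has expectation at most $C(RH\tau\log Q)^{1/2}$. Combining this with \eqref{G1} and \eqref{G2} completes the proof.
\end{proof}

\subsection{Universal sampling discretization for $p\in(0,\infty)$}

\begin{Theorem}\label{T-exp}
If $m\ge H\tau\log(2\kappa v)$, then
$$
\E\Delta\le C\Bigl(\frac{H\tau\log(2\kappa v)}m\Bigr)^{1/2}.
$$
\end{Theorem}

\begin{proof}
We apply Proposition~\ref{P-gauss} conditionally on $x_k=X_k$, with
$$
Q:=2v+H\max_i\int|g_i|^rd\sigma.
$$
Note that $R\le2+\Delta$. By Jensen's inequality and \eqref{chern},
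$$
\E\max_i\sum_{k=1}^m|g_i(X_k)|^r\le\log N+2m\max_i\|g_i\|_r^r.
$$
Also $H\max_i\|g_i\|_r^r=(6\kappa v)^{r/2}$ and $Hm^{-1}\log N\le Cv$. Hence $\E\log Q\le\log\E Q\le C\log(2\kappa v)$.

Since $0\in W$ and $G$ is symmetric, $\E\sup_W|G(|f|^p)|\le2\E\sup_WG(|f|^p)$. Gaussian symmetrization (see \cite{LT}) and the Cauchy--Schwarz inequality now give
$$
\E\Delta\le\sqrt{\frac{2\pi}m}\,\E\sup_{f\in W}|G(|f|^p)|\le C\Bigl(\frac{H\tau\log(2\kappa v)}m\Bigr)^{1/2}(2+\E\Delta)^{1/2}.
$$
By the assumption on $m$, this implies first $\E\Delta\le C$, and then the assertion.
\end{proof}

{\bf Proof of Theorem \ref{T-up}.}
If $C(p)$ is large enough, Theorem~\ref{T-exp} gives $\E\Delta\le\e/2$. Taking $u=\e^2m/(32H)$ in \eqref{bous}, we obtain $\PP(\Delta>\e)\le e^{-u}$. By homogeneity, $\Delta\le\e$ implies \eqref{ud}. \qed

\begin{Remark}
Condition \eqref{Cond2} was used only for vectors with at most $2v$ nonzero entries. Theorem~\ref{T-up} remains true under this weaker assumption, with $f$ understood as a coefficient vector throughout the proof.
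\end{Remark}

\section{Lower bounds for the universal sampling discretization}\label{S3}

\subsection{Preliminaries}

In this section $k\ge2$ is an even integer, $d$ is a positive integer, $n:=k+d$ and $F:=\mathbb F_2^n$. A \emph{flat} is an affine subspace of $F$ of dimension $d$. We write $\Ave$ for the average over all flats, or over all pairs of flats.

\begin{Lemma}\label{L-flats}
If $k\le2^d$, then
$$
\Ave_{V,V'}|V\cap V'|\exp\Bigl(\frac{kd}5\cdot\frac{|V\cap V'|}{2^d}\Bigr)\le4\cdot2^{3d-k}.
$$
\end{Lemma}

\begin{proof}
A nonempty intersection has dimension $d-j$, where $0\le j\le\min\{k,d\}$. A flat $V$ contains $2^j\binom dj_2\le4\cdot2^{j(d-j+1)}$ affine subspaces of this dimension, where $\binom dj_2$ is the Gaussian binomial coefficient. Each of them lies in a random flat $V'$ with probability
$$
2^{-k}\prod_{i=0}^{d-j-1}\frac{2^d-2^i}{2^n-2^i}\le2^{-k(d-j+1)}.
$$
Since $e^{1/5}\le2^{1/3}$, the contribution of a given $j$ to the average is at most
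$$
4\cdot2^{d-k}\cdot2^{e_j},\qquad e_j:=\tfrac13kd2^{-j}-(k-j)(d-j).
$$
If $j<\min\{k,d\}$, then $(k-j)(d-j)\ge kd/(j+1)^2\ge\frac13kd2^{-j}$, so $e_j\le0$. If $j=\min\{k,d\}$, then $k\le2^j$, so $e_j\le d$. Finally, $d+2^d\le2^{2d}$.
\end{proof}

We use Maurey's concentration inequality for permutations \cite{Mau}. In the form below it follows from Azuma's inequality, since the martingale differences are bounded by $2$.

\begin{Lemma}\label{L-maurey}
Let $\pi$ be a uniformly random permutation of $F$, and let $\varphi$ be $1$-Lipschitz for the distance $\#\{x\colon\pi(x)\ne\pi'(x)\}$. Then, for $u>0$,
$$
\PP(\varphi\le\E\varphi-u)\le\exp(-u^2/2^{n+3}).
$$
\end{Lemma}

The next lemma is needed only for $p>2$.

\begin{Lemma}\label{L-bent}
There is a function $\Phi\colon F\to\mathbb F_2$ such that at least one third of the $k$-dimensional linear subspaces $U\subset F$ satisfy
\be\label{bent}
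\Bigl|\sum_{a\in U}(-1)^{\Phi(a)+a\cdot y}\Bigr|=2^{k/2}\qquad\forall y\in F.
\ee
\end{Lemma}

\begin{proof}
Let $\Phi(a)=\sum_{i<j}c_{ij}a_ia_j$ with independent uniform $c_{ij}\in\mathbb F_2$. On a fixed $U$, the form $\Phi(a+a')+\Phi(a)+\Phi(a')$ is a uniformly random alternating bilinear form. It is nondegenerate with probability $\prod_{i=1}^{k/2}(1-2^{1-2i})\ge1/3$. In that case \eqref{bent} follows by expanding the square of the sum. Averaging over $U$ gives the required $\Phi$.
\end{proof}

\subsection{Permutations that detect every small sample}

For a function $w$ on $F$ and $S\subset F$, write $w(S):=\sum_{x\in S}w(x)$.

\begin{Proposition}\label{P-perm}
Let $0<\e\le1/2$, $2^d\ge(k/\e)^8$ and $B:=\e^{-2}kd/2000$. Let $\cV$ be a family containing at least one third of all flats. Then there are permutations $\pi_l$ of $F$, $1\le l\le2^{15d}$, with the following property. For every $w\colon F\to\{0,1,2,\dots\}$ with $0<w(F)\le B2^k$, there are $l$ and $V\in\cV$ such that
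$$
w(\pi_l^{-1}V)<e^{-4\e}2^{-k}w(F).
$$
\end{Proposition}

\begin{proof}
The assumptions imply
\be\label{small}
d\ge16,\quad k\le2^d,\quad\e^2\ge2^{-d/4},\quad B\le2^{d/2},\quad2B2^{-d}\le\e.
\ee
Fix $w$, let $S$ be its support, and let $s:=|S|\le B2^k$. Call $V\in\cV$ \emph{light} for a permutation $\pi$ if $w(\pi^{-1}V)<e^{-4\e}2^{-k}w(F)$. Let $\mathcal G$ be the set of permutations with no light flat. We will show that, for a uniformly random $\pi$,
\be\label{good}
\PP(\pi\in\mathcal G)\le\exp(-2^{k-13d-3}).
\ee
This suffices. Indeed, $B2^k\le2^n$, so there are at most $4^{2^n}$ functions $w$. For each of them, $2^{15d}$ independent permutations all lie in $\mathcal G$ with probability at most $\exp(-2^{n+d-3})<4^{-2^n}$.

Put $t:=20\e$, so that $t^2B=kd/5$. Let $\theta:=1-e^{-t}\le\min\{t,1\}$ and $\omega:=\exp(-\theta s2^{-k})$. Define
$$
Y_V:=e^{-t|\pi(S)\cap V|}\ \text{ if $V$ is light},\qquad Y_V:=0\ \text{ for all other flats}.
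$$

{\it Step 1. The first moment.}
Fix $V\in\cV$ and reveal the values $\pi(x)$, $x\in S$, one at a time. Each falls in $V$ with conditional probability at most
$$
\frac{2^d}{2^n-s}\le q:=2^{-k}(1+2B2^{-d}).
$$
By \eqref{small}, $q\le e^\e2^{-k}\le2^{1-k}\le1/2$. Thus the indicators of the events $\pi(x)\in V$ can be coupled with independent Bernoulli variables $b_x$ of mean $q$ that dominate them. Since $Y_V$ is a nonincreasing function of these indicators,
$$
\E Y_V\ge\E\bigl[e^{-t\sum b_x}\one_{\mathcal A}\bigr]=(1-\theta q)^s\,\PP'(\mathcal A).
$$
Here $\mathcal A$ is the event $\sum_{x\in S}w(x)b_x<e^{-4\e}2^{-k}w(F)$, and under $\PP'$ the $b_x$ are independent Bernoulli variables of mean
$$
\frac{qe^{-t}}{1-\theta q}\le qe^{-t(1-q)}\le e^{-8\e}2^{-k}.
$$
We used $1-\theta q\ge e^{-tq}$, which holds by convexity. By Markov's inequality, $\PP'(\mathcal A)\ge1-e^{-4\e}\ge\e$. Further, $1-y\ge e^{-y-y^2}$ for $0\le y\le1/2$, and
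$$
s\theta(q-2^{-k})\le2B^22^{-d}\le2,\qquad s\theta^2q^2\le\tfrac45kd2^{-k}\le d\log2.
$$
Hence $(1-\theta q)^s\ge e^{-2}2^{-d}\omega$. As $3e^2<23$, we obtain
\be\label{first}
\E\Ave_VY_V\ge\e2^{-d}\omega/23.
\ee

{\it Step 2. The second moment.}
We have $Y_VY_{V'}\le\prod_{y\in\pi(S)}(1-\theta\one_V(y))(1-\theta\one_{V'}(y))$, and $\pi(S)$ is a uniformly random $s$-element subset of $F$. By Maclaurin's inequality for elementary symmetric means,
$$
\E Y_VY_{V'}\le\bigl(1-2\theta2^{-k}+\theta^22^{-n}|V\cap V'|\bigr)^s\le\omega^2\exp\Bigl(\frac{kd}5\cdot\frac{|V\cap V'|}{2^d}\Bigr).
$$
For $y\in F$ put $Z_y:=\Ave_VY_V\one_V(y)$. By Lemma~\ref{L-flats},
\be\label{second}
\E\sum_{y\in F}Z_y^2=\Ave_{V,V'}|V\cap V'|\,\E Y_VY_{V'}\le4\cdot2^{3d-k}\omega^2.
\ee

{\it Step 3. Concentration.}
We may assume that $\mathcal G\ne\varnothing$. Let $\varphi(\pi)$ be the distance from $\pi$ to $\mathcal G$, attained at $\pi'$. The inverses of $\pi$ and $\pi'$ differ on a set $D$ of $\varphi(\pi)$ points. Every flat that is light for $\pi$ meets $D$, because otherwise it would be light for $\pi'$. Therefore
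$$
\Ave_VY_V\le\sum_{y\in D}Z_y\le\varphi(\pi)^{1/2}\Bigl(\sum_{y\in F}Z_y^2\Bigr)^{1/2}.
$$
Take expectations and apply the Cauchy--Schwarz inequality. By \eqref{first}, \eqref{second} and \eqref{small},
$$
\E\varphi\ge\frac{\e^22^{k-5d}}{4\cdot23^2}\ge2^{k-6d}.
$$
Since $\varphi=0$ on $\mathcal G$, Lemma~\ref{L-maurey} with $u=2^{k-6d}$ gives \eqref{good}.
\end{proof}

\subsection{Construction of the system}

{\bf Proof of Theorem \ref{T-low}.}
Let $k$ be the largest even integer with $2^k\le v$, and let $d:=\lfloor\frac1{16}\log_2(N/v)\rfloor$. We take $C_0=136$. Since $\e^{-1}\log_2v\ge4$, condition \eqref{range} gives $2^d\ge(k/\e)^8$. Moreover,
$$
2^k>v/4,\qquad k\ge\tfrac12\log_2v,\qquad d\ge\tfrac1{32}\log_2(N/v),\qquad2^n\cdot2^{15d}\le N.
$$
Take $\Phi$ from Lemma~\ref{L-bent}. Let $\cV$ consist of all flats $x_0+U^\perp$ such that $U$ satisfies \eqref{bent}, and let $\pi_l$, $l\le2^{15d}$, be given by Proposition~\ref{P-perm}. Let $L$ be the least power of two with $2^nL\ge N$, and let $\pi_l$ be the identity for $2^{15d}<l\le L$.

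Let $(\rho_l(z))_{l,z=1}^L$ be a Hadamard matrix. On $\Omega_1:=F\times\{1,\dots,L\}$ define
$$
h_{a,l}(x,z):=(-1)^{a\cdot\pi_l(x)}\rho_l(z),\qquad a\in F,\quad1\le l\le L.
$$
These functions are orthonormal for the uniform measure: for different $l$ sum over $z$, and for equal $l$ sum over $x$. So they are the columns of a Hadamard matrix of order $2^nL$.

Put
$$
\alpha:=\min\bigl\{K^{-1},\,8\cdot2^k(K2^k)^{-r/2}\bigr\},\qquad
\lambda:=\begin{cases}0,&\alpha=K^{-1},\\K^{-1/2},&\alpha<K^{-1}.\end{cases}
$$
The second case occurs only for $p>2$. In both cases
$$
b:=2^k(\lambda2^{-k/2})^p\le\alpha/8.
$$
Let $\Omega$ be the disjoint union of $\Omega_1$ and a copy $\Omega_2$ of it. Let $\mu$ be uniform on each of them, with $\mu(\Omega_1)=\alpha$. Define
$$
g_{a,l}:=h_{a,l}\ \text{ on }\Omega_1,\qquad g_{a,l}:=\lambda(-1)^{\Phi(a)}h_{a,l}\ \text{ on }\Omega_2.
$$
Let $\D_N$ consist of $N$ of these functions, including all those with $l\le2^{15d}$. They are orthogonal and bounded by $1$, and
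$$
\|g_{a,l}\|_2^2=\alpha+(1-\alpha)\lambda^2\ge K^{-1},\qquad\|g_{a,l}\|_r^r\le\alpha+\lambda^r\le9K^{-r/2}.
$$
Thus \eqref{Cond1} and \eqref{Cond2} hold, and $\kappa\le9$. For $p\le2$ we have $\|g_{a,l}\|_2^2=K^{-1}$. If also $K=1$, then $\alpha=1$ and we discard $\Omega_2$. This gives the Hadamard system when $N$ is a power of two.

Suppose that $\xi^1,\dots,\xi^m$ satisfy \eqref{ud}. Let $w(x)$ be the number of $j$ with $\xi^j\in\{x\}\times\{1,\dots,L\}\subset\Omega_1$. For $l\le2^{15d}$ and $V=x_0+U^\perp\in\cV$, put
$$
y:=\frac{w(F)}m,\qquad y_{l,V}:=\frac{2^kw(\pi_l^{-1}V)}m,
$$
and consider
$$
f:=2^{-k}\sum_{a\in U}(-1)^{a\cdot x_0}g_{a,l}\in\Sigma_v(\D_N).
$$
On $\Omega_1$ we have $|f(x,z)|=\one_V(\pi_l(x))$. On $\Omega_2$ we have $|f|=\lambda2^{-k/2}$, by \eqref{bent}. Hence
$$
2^k\|f\|_p^p=\alpha+(1-\alpha)b,\qquad\frac{2^k}m\sum_{j=1}^m|f(\xi^j)|^p=y_{l,V}+(1-y)b,
$$
and \eqref{ud} gives
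$$
|y_{l,V}-\alpha|\le\tfrac98\e\alpha+\tfrac18|y-\alpha|.
$$
The family $\cV$ is translation invariant, and $y$ is the average of $y_{l,V}$ over the translates of $V$. It follows first that $|y-\alpha|\le\frac97\e\alpha$, and then that $|y_{l,V}-\alpha|\le\frac97\e\alpha$. In particular, $0<y\le2\alpha$ and
$$
\frac{y_{l,V}}y\ge\frac{1-9\e/7}{1+9\e/7}\ge e^{-4\e}\qquad\text{for all }l\le2^{15d},\ V\in\cV.
$$
By Proposition~\ref{P-perm}, this forces $w(F)>B2^k$. Consequently,
$$
m=\frac{w(F)}y\ge\frac{B2^k}{2\alpha}\ge\frac{B(K2^k)^{r/2}}{16}\ge c(p)\e^{-2}(Kv)^{r/2}\log v\log(N/v),
$$
as required. \qed

\begin{Remark}\label{R-open}
A Hadamard system is discretized exactly by its $N$ rows. So the last assertion of Theorem~\ref{T-low} requires $N\ge c\e^{-2}v\log v$, and a condition such as \eqref{range} is unavoidable there. We have not optimized $C_0$, and we do not determine the worst-case order for smaller $N$.

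For general systems with $K$ larger than any fixed power of $v$, our upper and lower bounds differ by a factor of order at most $\log(Kv)/\log v$. We do not know which is sharp. Finally, Theorem~\ref{T-low} concerns specially constructed systems. It does not decide whether well-chosen points improve on random ones for the trigonometric or the Walsh system.
\end{Remark}

\end{document}
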